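# Time change rigidity for unipotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the isomorphism rigidity of unipotent actions survives integrable orbit equivalence in every dimension, with horospherical groups as the only possible exceptions. Let $\Gamma$ be an irreducible lattice in a semisimple group $G$, and let $U<G$ be a connected unipotent subgroup that is not horospherical. Then every integrable orbit equivalence between the action of $U$ on $G/\Gamma$ and another such action is an algebraic isomorphism, up to a displacement along orbits. This classifies abelian unipotent actions on irreducible quotients up to Kakutani equivalence. The method also gives a short new proof of the rigidity theorem of Lindenstrauss and Wei for flows.

## 1. Introduction

This paper concerns **time changes** of measure preserving actions of nilpotent Lie groups. Their distortion has to be restricted, since all free ergodic $\mathbb R^d$-actions with $d\ge2$ are orbit equivalent by maps that are smooth along orbits [Ru]. For flows one asks for an integrable speed, which gives Kakutani equivalence. For its extension to $\mathbb R^d$-actions see [FN] and the account in [KKVW]. The simplest equivalence class is that of the **loosely Kronecker** actions.

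Let $G$ be the identity component of a real semisimple linear algebraic group without compact factors. Let $\Gamma<G$ be a lattice such that $G$ acts faithfully on $X=G/\Gamma$, and let $m$ be the Haar probability measure. If $U<G$ is a connected unipotent subgroup acting ergodically, we call $(X,U)$ a **unipotent action**. Ratner and Witte proved that measurable isomorphisms of unipotent flows are affine [R3, Wi].

Ratner showed that horocycle flows are loosely Kronecker [R1] and that their squares are not [R2], and she raised the question of the Kakutani classification [R5]. Kanigowski, Vinhage and Wei determined which unipotent flows are loosely Kronecker [KVW]. Lindenstrauss and Wei proved that all the others are rigid under time change [LW]. Nguyen and Wei extended this to flows induced from $\mathfrak{sl}_2$ on quotients of general algebraic groups [NW]. These rigidity theorems concern $\dim U=1$, and their proofs are built on an $\mathfrak{sl}_2$-triplet.

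Call $U$ **horospherical** if it is the unipotent radical of a parabolic subgroup. Kanigowski, Kunde, Vinhage and Wei recently proved that abelian horospherical actions are loosely Kronecker, as the first half of a dichotomy in higher dimension [KKVW]. We prove the second half, and do so without assuming that $U$ is abelian.

Let $(X',U')$ be a second unipotent action. An **orbit equivalence** is a measure class preserving Borel bijection $\psi:X_0\to X_0'$ between conull sets that takes $Ux\cap X_0$ onto $U'\psi(x)\cap X_0'$. Its cocycle is defined by
$$\psi(ux)=\tau(u,x)\psi(x).$$
Let $|u|$ be the distance from $u$ to $e$ in a right invariant Riemannian metric on $U$, and similarly on $U'$. We call $\psi$ **Lipschitz** if for every $\eta>0$ there are a constant $C$ and a set $K$ with $m(K)>1-\eta$ such that
$$C^{-1}|u|-C\le|\tau(u,x)|\le C|u|+C\qquad\text{whenever }x,ux\in K.$$
Every integrable orbit equivalence is Lipschitz (Appendix A). In particular, so are Kakutani equivalences of flows and of $\mathbb R^d$-actions.

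We call $\psi$ **affine up to displacement** if there are an isomorphism $\Phi:G\to G'$, an element $g_0\in G'$ and a measurable $\omega:X\to U'$ such that
$$\Phi(U)=U',\qquad\Phi(\Gamma)=g_0\Gamma'g_0^{-1},\qquad\psi(g\Gamma)=\omega(g\Gamma)\Phi(g)g_0\Gamma'\quad\text{a.e.}$$

**Theorem 1.1.** *Let $\psi$ be a Lipschitz orbit equivalence between unipotent actions $(X,U)$ and $(X',U')$ whose lattices are irreducible. Then exactly one of the following holds.*

1. *Both $U$ and $U'$ are horospherical.*
2. *Neither is horospherical, and $\psi$ is affine up to displacement.*

The loosely Kronecker $\mathbb R^d$-actions form one Kakutani class [FN]. Together with [KKVW], the theorem therefore gives a classification.

**Corollary 1.2.** *Two unipotent $\mathbb R^d$-actions with irreducible lattices are Kakutani equivalent if and only if both are horospherical, or they are affinely isomorphic after a linear change of time. Such an action is loosely Kronecker if and only if it is horospherical.*

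For example, on $\mathrm{SL}_n(\mathbb R)/\Gamma$ the group of first row unipotent matrices is loosely Kronecker, while all its nontrivial proper connected subgroups are rigid.

For a general lattice, $G$ is an almost direct product of normal subgroups $G_i$ in which $\Gamma\cap G_i$ is an irreducible lattice. Call $G_i$ a **horospherical factor** if the projection of $\mathfrak u$ to $\mathfrak g_i$ is contained in $\mathfrak u$ and is the nilradical of a parabolic subalgebra of $\mathfrak g_i$.

Call $(X,U)$ **renormalizable** if some $\mathbf a\in\mathfrak g$ normalizes $\mathfrak u$, is diagonalizable on $\mathfrak u$ with positive eigenvalues, and has an eigenvector for the least of them that generates an ergodic flow. The last condition is automatic for irreducible lattices.

**Theorem 1.3.** *Suppose $(X,U)$ is renormalizable and has no horospherical factor. Then every Lipschitz orbit equivalence from it to a unipotent action is affine up to displacement.*

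Every unipotent flow is renormalizable by the Jacobson–Morozov theorem, and it has a horospherical factor exactly in the loosely Kronecker case. So Theorem 1.3 contains the rigidity statement of [LW].

We do not decide whether nonabelian horospherical actions are flexible, and we treat reducible lattices only under the hypothesis of Theorem 1.3. Ravotti and Wei [RW] prove rigidity theorems of a different kind for time changes of abelian unipotent actions, under regularity assumptions transverse to the orbits. We make no such assumption.

## 2. Overview of the argument

Two nearby orbits stay close during a window of time of size $r$ when their relative position lies in a Kakutani–Bowen ball [KVW, LW]. We describe this ball by an operator norm $N_r$. Our first step shows that a typical point is fixed by no $\gamma\ne e$ with $N_r(\gamma)\le r^\kappa$. This is where horospherical groups are excluded. As in [LW], we use a Chevalley representation and a Remez inequality. The renormalizing element used there is replaced by a projection in a symmetric space.

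The Main Lemma says that $\psi$ preserves Kakutani–Bowen balls. It descends from Ratner's covering argument [R2] and from the Main Lemma of [LW]. It implies that $\psi$ is equivariant for the normalizer of $U$, up to displacements along orbits.

We then show that these displacements have polynomial tails. A large displacement shears a Kakutani–Bowen ball visibly, so it can occur only on a thin subset of the ball. If $U$ is expanded by a normalizing element $a$, the tail bound makes the maps $a'^{-n}\psi a^n$ converge. Renormalizing in this way is the strategy of [R6] and [LW]. Ratner's measure classification then identifies the limit.

A general $U$ has no such element, and we enlarge it. We find a unipotent group $W$ normalizing $U$, and a one-parameter group $v_t$ that normalizes $W$ but moves $U$. The map $\psi$ is an orbit equivalence for $W$, at first with only polynomial distortion. We lower the distortion in finitely many steps, using commutators of $v_t$ with long elements of $U$. In the end $\psi$ is Lipschitz for $W$, and we repeat.

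### 2.1. Reader's guide and conventions

Sections 3 and 4 contain preliminaries and the estimate on returns. The Main Lemma is proved in §5, and the normalizer is treated in §6. Theorem 1.3 is proved in §7. The enlargement is carried out in §8, and Theorem 1.1 is deduced in §9.

A statement holds **on a large set** if, for every $\eta>0$, it holds on a set of measure greater than $1-\eta$. The constants $C$, and those implied by $\ll$ and $\asymp$, may depend on $\eta$ and on the windows in use. They never depend on $r$ or on the points. Constants in *exponents*, written $O(\cdot)$, depend only on the groups, lattices and representations, and on a lower bound $\kappa_0$ for the degrees defined in §3.2. We omit primes on the norms attached to $G'$.

## 3. Notations and preliminaries

### 3.1. Homogeneous spaces

By Chevalley's theorem there are a representation $V$ of $G$, of dimension $d$, and a vector $\mathbf o$ whose stabilizer is $U$ and whose orbit spans $V$. The kernel is a normal unipotent subgroup, hence trivial. We regard $G$ and $\mathfrak g$ as subsets of $\operatorname{End}V$. Fix a Euclidean norm with $\|\mathbf o\|=1$ for which $G$ is self-adjoint [Mo].

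The orbit map has a rational section that is regular at $\mathbf o$ and sends $\mathbf o$ to $e$ [Ro]. So if $\|g\mathbf o-\mathbf o\|\le\delta$ with $\delta$ small, we can write
$$g=b(g)\pi(g),\qquad\pi(g)\in U,\quad\|b(g)-1\|\ll\delta,$$
where $b(g)$ is a rational function of $g\mathbf o$. For $\zeta\in\mathfrak u$ we have $\|\zeta g\mathbf o\|\ll\delta\|\zeta\|$. Differentiating the decomposition therefore gives
$$\tfrac{d}{dt}\big|_{t=0}\,\pi(e^{t\zeta}g)\pi(g)^{-1}=\zeta+O(\delta\|\zeta\|).\tag{3.1}$$

We often use the Cayley–Hamilton theorem as follows. Suppose $f$ is holomorphic near a fixed compact set containing the spectrum of $T\in\operatorname{End}V$. Then $f(T)$ is a polynomial in $T$ of degree less than $d$, with bounded coefficients. Hence, for every operator norm $N$ and every $g\in G$,
$$N(f(T))\ll(1+N(T))^d,\qquad N(g^{-1})\ll N(g)^d.\tag{3.2}$$

**Lemma 3.1.** *The normalizer $N(U)$ acts essentially freely on $X$. If $gx\in Ux$ for a set of $x$ of positive measure, then $g\in U$.*

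*Proof.* An algebraic condition on $h\gamma h^{-1}$ that holds for a set of $h$ of positive measure holds for all $h$.

If the first assertion fails, $N(U)$ contains the normal closure of some $\gamma\in\Gamma\setminus\{e\}$, and hence some $G_i$. Then $\mathfrak u\cap\mathfrak g_i$ is an ideal of nilpotent elements, so it is zero. Thus $[\mathfrak g_i,\mathfrak u]=0$, contradicting ergodicity.

In the second assertion, the conjugacy class of some $\gamma\in\Gamma$ lies in $Ug$. The commutators $[h,\gamma]$ then generate a normal subgroup of $G$ inside $U$. So $\gamma$ is central, $\gamma=e$, and $g\in U$. ∎

**Lemma 3.2.** *Put $\mathfrak u_i=\mathfrak u\cap\mathfrak g_i$, and let $\mathfrak u_i^\perp\subset\mathfrak g_i$ be its orthogonal space for the Killing form. If $[\mathfrak u,\mathfrak u_i^\perp]\subset\mathfrak u_i$, then $G_i$ is a horospherical factor.*

*Proof.* By Engel's theorem the normalizer of $\mathfrak u_i$ in $\mathfrak g_i$ is orthogonal to $\mathfrak u_i$. By hypothesis it therefore equals $\mathfrak p=\mathfrak u_i^\perp$. Since $\mathfrak u_i$ lies in the nilradical of a minimal parabolic subalgebra, $\mathfrak p$ contains that subalgebra. So $\mathfrak p$ is parabolic, with nilradical $\mathfrak u_i$.

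The projection of $\mathfrak u$ to $\mathfrak g_i$ lies in $\mathfrak p$ and consists of nilpotent elements that are central modulo $\mathfrak u_i$. Hence it equals $\mathfrak u_i$. ∎

### 3.2. Windows

A **filtration** of $\mathfrak u$ is given by a basis $e_i$ and degrees $\alpha_i>0$, such that the spaces $\mathfrak u_{\ge\alpha}=\operatorname{span}\{e_i:\alpha_i\ge\alpha\}$ satisfy $[\mathfrak u_{\ge\alpha},\mathfrak u_{\ge\beta}]\subset\mathfrak u_{\ge\alpha+\beta}$. If subspaces that generate $\mathfrak u$ are assigned degrees, they **generate** a smallest filtration. All our degrees lie in $[\kappa_0,\dim\mathfrak g]$.

Let $\Delta_re_i=r^{\alpha_i}e_i$, and let $\mathfrak b_r$ be the image of the cube $[-1,1]^{\dim\mathfrak u}$ under $\Delta_r$. The sets $\mathcal B_r=\exp\mathfrak b_r$, $r\ge1$, are the **windows**. In the **rescaled** coordinates $\Delta_r^{-1}\log$, the group law converges as $r\to\infty$ to that of the graded group $\operatorname{gr}U$. Hence $\mathcal B_r\mathcal B_r\subset\mathcal B_{Cr}$ and $\operatorname{vol}\mathcal B_r\asymp r^{\sum\alpha_i}$.

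The **standard** filtration is generated by $\mathfrak u$ in degree 1. Its windows are comparable to the metric balls $U_r$ [Gu], and we use the balls in their place.

The maximal inequality holds for averages over windows [Te]. So if $m(K)$ is close enough to 1, then on a large set of $x$ the set $\{u:ux\in K\}$ has density close to 1 in every window.

Let $f$ be a polynomial of bounded degree on $U$, and let $E\subset\mathcal B_{Cr}$ have volume at least $\rho\operatorname{vol}\mathcal B_r$. The Remez inequality [BG] gives, for $\lambda\ge1$,
$$\sup_{\mathcal B_{\lambda r}}|f|\ll(\lambda/\rho)^{O(1)}\sup_E|f|.\tag{3.3}$$

If $u\in\mathcal B_r$ and $C$ is large, then $\mathcal B_{Cr}$ and $\mathcal B_{Cr}u$ share most of their volume. So the identity
$$\tau(u,x)=\tau(pu^{-1},ux)^{-1}\tau(p,x)\tag{3.4}$$
turns a bound valid for most $p\in\mathcal B_{Cr}$, at both $x$ and $ux$, into a bound for $\tau(u,x)$. In particular, for any orbit equivalence, $\tau(u,x)$ is bounded when $u$ is bounded and $x,ux$ lie in a large set. Applying this to $\psi^{-1}$, we see that a sufficiently separated subset of an orbit has a separated image. This gives the following.

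**Lemma 3.3.** *Let $K$ be a suitable large set. If $x\in K$ and $Ex\subset K$, then the unit neighbourhood of $\tau(E,x)$ has volume $\gg\operatorname{vol}E$.*

Given windows on $U$ and $U'$, we say that $\psi$ is **Lipschitz for them** if, on a large set $K$,
$$\tau(u,x)\in\mathcal B'_{Cr}\qquad\text{whenever }u\in\mathcal B_r\text{ and }x,ux\in K.$$
Lemma 3.3 then gives $\operatorname{vol}\mathcal B_r\ll\operatorname{vol}\mathcal B_r'$. The windows are **admissible** if also $\operatorname{vol}\mathcal B'_r\ll\operatorname{vol}\mathcal B_r$. This holds if $\psi^{-1}$ is Lipschitz for them too. In particular, the standard windows are admissible for a Lipschitz orbit equivalence.

### 3.3. Kakutani–Bowen norms

For $\mathbf p\in V$ put $\|\mathbf p\|_r=\sup_{u\in\mathcal B_r}\|u\mathbf p\|$. Let $N_r$ be the corresponding operator norm, and let $\nu_r(T)=\max(\|T\|,N_r(T))$. By (3.3), replacing $r$ by $\lambda r$ changes these norms by a factor $\ll\lambda^{O(1)}$. In particular,
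$$N_r(u)\ll\lambda^{O(1)}\qquad\text{for }u\in\mathcal B_{\lambda r}.\tag{3.5}$$
In the rest of this subsection the windows are standard.

**Lemma 3.4.** *Let $\delta$ be small, and suppose $\|g-1\|\le\delta$ and $\|g\mathbf o-\mathbf o\|_r\le\delta$. Then there is an injective 2-Lipschitz map $h:U_r\to U$, with $h(e)=e$ and Jacobian at least $1/2$, such that $\|ugh(u)^{-1}-1\|\ll\delta$. Consequently $N_r(g)\ll1$.*

*Proof.* Put $h(u)=\pi(g)^{-1}\pi(ug)$ on $U_{3r}$. By (3.1), its derivative is within $O(\delta)$ of the identity. Two points with the same image are $O(\delta)$-close, and hence equal. Finally $\|ug\mathbf p\|\ll\|h(u)\mathbf p\|\ll\|\mathbf p\|_r$. ∎

The hypothesis holds if $\nu_r(g-1)\le\delta$, and we think of this condition as defining the Kakutani–Bowen ball.

We need a second norm, which records only how $G$ acts transversally to the $U$-orbits. Let $\|\cdot\|_r^*$ be the norm whose unit ball is
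$$\mathcal C_r=\operatorname{conv}\{\pm e^{\xi}\mathbf o:\xi\in\mathfrak g,\ \nu_r(\xi)\le1\},$$
and let $N_r^*$ be its operator norm.

**Lemma 3.5.**

1. *Replacing the bound 1 by another positive constant changes $\mathcal C_r$ by a bounded factor. In particular $\|\cdot\|^*_{2r}\asymp\|\cdot\|_r^*$.*
2. *$N_r^*(\xi)\ll N_r(\xi)$ for $\xi\in\mathfrak g$. Hence $N_r^*(g)\ll N_r(g)^{O(1)}$ if $g\in U$ or $g$ is close to $e$.*
3. *$\|\mathbf p\|\ll\|\mathbf p\|_r^*\ll r^{O(1)}\|\mathbf p\|$.*

*Proof.* For (1), let $\nu_r(\xi)$ be bounded and let $n$ be a large constant. Then $e^\xi$ is a bounded combination of the powers $e^{j\xi/n}$ with $j<d$.

For (2), let $N_r(\xi)$ and $\nu_r(\xi_1)$ be at most a small constant. The vector $e^\xi e^{\xi_1}\mathbf o$ is close to $\mathbf o$ in $\|\cdot\|_r$. It equals $g\mathbf o$ with $g=b(e^\xi e^{\xi_1})$, and $\nu_r(\log g)\ll1$ by Lemma 3.4 and (3.2). By (1) we get $N_r^*(e^\xi)\ll1$, and then $N_r^*(\xi)\ll1$ by (3.2). The statement about $g$ follows by applying (3.2) to $\log$ and $\exp$.

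For (3), note that $\mathcal C_r$ is bounded. The upper bound follows from (2), since $V$ is spanned by the vectors $\xi_1\cdots\xi_j\mathbf o$ with $j\le d$. ∎

## 4. Measure estimate of exceptional returns

**Proposition 4.1.** *Suppose $(X,U)$ has no horospherical factor, and let $\kappa_0>0$. There is $\kappa>0$ with the following property. For each dyadic $r$, let $\|\cdot\|_{(r)}$ be a norm on $V$, with operator norm $N_{(r)}$, such that*
$$\|\mathbf p\|\ll\|\mathbf p\|_{(r)},\qquad\|\mathbf o\|_{(r)}\ll1,\qquad N_{(r)}(e^\zeta)\ll1\quad\text{for }\zeta\in\mathfrak u,\ \|\zeta\|\le r^{\kappa_0}.$$
*Then on a large set of $x$, and for all large $r$, no $\gamma\ne e$ fixing $x$ satisfies $N_{(r)}(\gamma)\le r^\kappa$.*

This applies to $N_r$ for any windows, and to $N_r^*$.

*Proof.* Write $N=N_{(r)}$, and let $B$ be the unit ball of $\mathfrak g$.

*Step 1: centering.* By John's theorem, the norm is comparable to a Euclidean one. Up to scale, this is a point of the symmetric space of $\mathrm{SL}(V)$, which $g\in G$ moves by $O(1+\log N(g))$. The symmetric space of $G$ is a closed convex subset. Nearest point projection to it is $G$-equivariant and does not increase distances. Hence there is $g_r\in G$ with
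$$\|g_r^{-1}gg_r\|\ll N(g)^{O(1)}\qquad\text{for all }g\in G.\tag{4.1}$$
Put $\tilde N(T)=N(g_rTg_r^{-1})$.

*Step 2: for each $i$, the supremum $L$ of $\tilde N$ on $B\cap\mathfrak g_i$ satisfies $L\gg r^{\kappa_0/2}$.* Let $\Lambda=\operatorname{Ad}(g_r)(B\cap\mathfrak g_i)$. For $\xi\in\Lambda$ we have $\|\xi\mathbf o\|\ll L$, so
$$\Lambda\subset CLB+\mathfrak u_i.$$
The Killing form is invariant, so the polar of $\Lambda$ in $\mathfrak g_i$ lies in $C\Lambda$. It follows that $B\cap\mathfrak u_i^\perp\subset CL\Lambda$.

By Lemma 3.2, there are unit vectors $\zeta\in\mathfrak u$ and $\xi\in\mathfrak u_i^\perp$ with $[\zeta,\xi]\notin\mathfrak u_i$. For $|t|\le r^{\kappa_0}$, (4.1) gives $\operatorname{Ad}(e^{t\zeta})\Lambda\subset C\Lambda$. Therefore
$$\operatorname{Ad}(e^{t\zeta})\xi\in CL^2B+\mathfrak u_i.$$
Modulo $\mathfrak u_i$, the left side is a fixed nonconstant polynomial in $t$. So $L^2\gg r^{\kappa_0}$.

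*Step 3: conjugates of a lattice element.* Let $\gamma\in\Gamma\setminus\{e\}$. Its image in some $\operatorname{Ad}G_i$ is nontrivial. For each simple ideal $\mathfrak s\subset\mathfrak g_i$ we then have
$$\|(1-\operatorname{Ad}\gamma)|_{\mathfrak s}\|\gg\|\gamma\|^{-O(1)}.$$
If $\mathfrak g_i$ is simple, this is discreteness. Otherwise the lattice is arithmetic [Ma], and this is Liouville's inequality.

Let $T=g_0\gamma g_0^{-1}$, where $\|g_0\|,\|\gamma\|\le R$. Fix a compact neighbourhood $\Omega$ of $e$ in $G$, and put $M=\sup_{h\in\Omega}\tilde N(hTh^{-1})$. In any fixed representation, $h\xi$ is a bounded combination of elements of $\Omega$ when $h\in\Omega$ and $\xi\in B$. Apply this to conjugation on $\operatorname{End}V$ and use (3.2). We obtain
$$\tilde N\big(\operatorname{Ad}(h)(\xi-\operatorname{Ad}(T)\xi)\big)=\tilde N\big(h[\xi,T]h^{-1}\cdot hT^{-1}h^{-1}\big)\ll M^{d+1}.$$
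For a unit vector $\xi_1\in\mathfrak s$, the convex hull of $\pm\operatorname{Ad}(\Omega)\xi_1$ contains a ball of fixed radius in $\mathfrak s$. Hence $L\ll M^{d+1}R^{O(1)}$.

Matrix coefficients $f$ of a fixed representation are analytic and form a finite-dimensional space. They therefore satisfy $\operatorname{vol}\{h\in\Omega:|f(h)|\le t\sup_\Omega|f|\}\ll t^\alpha$ for some $\alpha>0$ [KM1, §3]. With Step 2 this gives, for some $c>0$,
$$\operatorname{vol}\{h\in\Omega:\tilde N(hTh^{-1})\le r^\kappa\}\ll r^{-c}(r^\kappa R)^{O(1)}.\tag{4.2}$$

*Step 4: counting.* Outside a set of $x$ of measure $\ll r^{-c'\kappa}$, we can write $g_r^{-1}x=g\Gamma$ with $\|g\|\le r^\kappa$ [KM2, §5]. An exceptional element fixing $x$ has the form $g_rg\gamma g^{-1}g_r^{-1}$ with $\gamma\in\Gamma\setminus\{e\}$. By (4.1), $\|\gamma\|\ll r^{O(\kappa)}$.

There are $\ll r^{O(\kappa)}$ such $\gamma$, and the possible $g$ are covered by $\ll r^{O(\kappa)}$ sets $\Omega g_0$. By (4.2), the exceptional set has measure $\ll r^{-c'\kappa}+r^{O(\kappa)-c}$. For small $\kappa$ this is summable over dyadic $r$. ∎

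## 5. Main Lemma

Suppose $\psi$ is continuous on a compact set $K$, and let $x,x_1\in K$ be close. Then there is a unique $\theta$ close to $e$ with $\psi(x_1)=\theta\psi(x)$. We denote it by $\theta(x_1,x)$. It tends to $e$ uniformly as $d(x_1,x)\to0$.

**Lemma 5.1 (Main Lemma).** *Suppose $(X',U')$ has no horospherical factor, and fix admissible windows for an orbit equivalence $\psi$. There are $\epsilon_1>0$, depending only on the same data as our exponents, and a large compact set $K$, such that for each $C_0$ there is $\delta>0$ with the following property.*

*Let $x,x_1\in X$, $r\ge1$ and $0\le\epsilon\le\epsilon_1$. Let $e\in E\subset\mathcal B_r$, and let $h:E\to U$ satisfy $h(e)=e$. Assume:*

1. *$E$ has density at least $3/4$ in $\mathcal B_s$ for $1\le s\le r$;*
2. *for $u\in E$, the points $ux_1$ and $h(u)x$ lie in $K$ and are $\delta$-close;*
3. *$h(u')h(u)^{-1}\in\mathcal B_{C_0s^{1+\epsilon}}$ whenever $u,u'\in E$ and $u'u^{-1}\in\mathcal B_s$.*

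*Then $N_r(\theta(x_1,x))\ll r^{O(\epsilon)}$.*

*Proof.* Choose $K$ so that $\psi$ is continuous and Lipschitz on it, Lemma 3.3 applies, and Proposition 4.1 holds on $\psi(K)$. Put $\theta_u=\theta(ux_1,h(u)x)$. For $u,u'\in E$ let
$$P=\tau(u'u^{-1},ux_1),\qquad Q=\tau\big(h(u')h(u)^{-1},h(u)x\big).$$
Then $\gamma=Q^{-1}\theta_{u'}^{-1}P\theta_u$ fixes the point $\psi(h(u)x)\in\psi(K)$.

Let $\beta$ be small compared with $\kappa$, and let $\epsilon_1$ be small compared with $\beta$. For dyadic $s$ put
$$E_s=\{u\in E:N_s(\theta_u)\le s^\beta\}.$$
Let $s$ be large, and let $u,u'\in E_s$ lie in one translate $\mathcal B_sz$. By (3.2) and (3.5), $N_s(\gamma)\ll s^{O(\beta)}$. So $\gamma=e$, that is, $P\theta_u=\theta_{u'}Q$. It follows that
$$\|P\theta_u\mathbf p\|\ll\|Q\mathbf p\|\ll s^{O(\epsilon)}\|\mathbf p\|_s\qquad(\mathbf p\in V).$$

Suppose $E_s$ has density $\rho$ in $\mathcal B_sz$. Fix $u$ and let $u'$ vary. The last bound persists on the unit neighbourhood of the resulting set of $P$'s. By Lemma 3.3 and admissibility, this neighbourhood has density $\gg\rho$ in $\mathcal B'_{Cs}$. So (3.3) gives
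$$N_{2s}(\theta_u)\ll s^{O(\epsilon)}\rho^{-O(1)}\qquad\text{for every }u\in E_s\cap\mathcal B_sz.\tag{5.1}$$

Consequently there is $\beta'>0$ such that $E_s\cap\mathcal B_sz\subset E_{2s}$ whenever $\rho\ge s^{-\beta'}$. Thus $E_s\setminus E_{2s}$ has density at most $s^{-\beta'}$ in every translate of $\mathcal B_s$. It therefore has density $\ll s^{-\beta'}$ in $\mathcal B_t$ for all $t\ge s$.

Choose $s_0$ so large that these densities, over dyadic $s\ge s_0$, have sum at most $1/4$. Then choose $\delta$ so small that $E_{s_0}=E$. For dyadic $t\in[s_0,r]$, the set $E_t$ now has density at least $1/2$ in $\mathcal B_t$. By (5.1) and induction, $e\in E_t$ for all these $t$. A last application of (5.1) proves the lemma. ∎

From now on $\psi$ is a Lipschitz orbit equivalence. The windows are standard until §8.

**Corollary 5.2.** *Suppose $(X',U')$ has no horospherical factor. There are a large set $K$ and $\delta>0$ such that $N_r(\theta(gx,x))\ll1$ whenever $x,gx\in K$ and $\nu_r(g-1)\le\delta$.*

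*Proof.* Apply Lemma 5.1 with $\epsilon=0$ and the map $h$ of Lemma 3.4. Let $E$ be the set of $u$ for which $ugx$ and $h(u)x$ lie in the compact set of that lemma. The maximal inequality gives condition (1) when $x$ and $gx$ lie in a large set. ∎

**Proposition 5.3.** *If one of the two actions has a horospherical factor, then so does the other.*

*Proof.* Suppose $G_1$ is a horospherical factor of $(X,U)$ and $(X',U')$ has none. Grade $\mathfrak g_1=\bigoplus\mathfrak g^j$ so that $\mathfrak u_1=\bigoplus_{j>0}\mathfrak g^j$ is generated by $\mathfrak g^1$. Let $d_r\in G_1$ act on $\mathfrak g^j$ by $r^j$. Let $P^-<G_1$ be the connected subgroup with Lie algebra $\bigoplus_{j\le0}\mathfrak g^j$.

For a unit vector $\xi\in\operatorname{Lie}P^-$ and $u\in U_r$, the vector $\operatorname{Ad}(ud_r)\xi$ is the sum of a bounded vector and an element of $\log U_{Cr}$. Hence $\nu_r(\operatorname{Ad}(d_r)\xi)\ll1$. So if $\mathcal W$ is a small neighbourhood of $e$ in $P^-$, then $\nu_r(d_rhd_r^{-1}-1)\le\delta$ for all $h\in\mathcal W^{-1}\mathcal W$ and all $r$.

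Take $K$ as in Corollary 5.2, with $\psi$ Lipschitz on it. Let $F$ be the intersection of $d_r^{-1}K$ with a fixed compact set, so that $m(F)>1/2$. Let $D$ be a ball of large fixed radius in $U\cap G_1$. For some $z$, the set $D_z=\{u\in D:uz\in F\}$ has at least half the volume of $D$.

All $G_1$-orbits have the same finite volume. So if $D$ is large enough, the map $(h,u)\mapsto huz$ is not injective on $\mathcal W\times D_z$. Let $huz=h'u'z$ be a coincidence. Since $\mathcal W$ is small and $uz$ lies in a fixed compact set, $u'u^{-1}$ is bounded away from $e$. Put
$$x=d_ruz,\qquad g=d_rh'^{-1}hd_r^{-1},\qquad\tilde u=d_ru'u^{-1}d_r^{-1}.$$
Then $x$ and $gx=\tilde ux$ lie in $K$. Also $|\tilde u|\ll r$, and $|\tilde u|\to\infty$ as $r\to\infty$.

The element $\tau(\tilde u,x)^{-1}\theta(gx,x)$ fixes $\psi(x)$. It is nontrivial for large $r$, and its norm $N_r$ is bounded. This contradicts Proposition 4.1. ∎

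## 6. Compatibility of the normalizer

In §§6–8 neither action has a horospherical factor. So Corollary 5.2 applies to both $\psi$ and $\psi^{-1}$.

Conjugation by an element of $N(U)$ near $e$ is 2-Lipschitz on $U$. Such elements therefore have $N_r\ll1$, and (3.2) gives
$$\nu_r(\xi)\ll\|\xi\|\qquad\text{for all }\xi\in\operatorname{Lie}N(U),\ r\ge1.\tag{6.1}$$

**Proposition 6.1.** *There is an isomorphism $\varphi:N(U)^\circ/U\to N(U')^\circ/U'$ such that $\psi(nx)\in\varphi(nU)\psi(x)$ a.e., for each $n\in N(U)^\circ$.*

*Proof.* Let $n$ be close to $e$. By (6.1) and Corollary 5.2, for $x\in K\cap n^{-1}K$ the element $\theta=\theta(nx,x)$ has $N_r(\theta)\ll1$ for all $r$. The polynomial $u\mapsto u\theta\mathbf o$ on $U'$ is then bounded, hence constant. So $\theta\in N(U')$.

The set where $\psi(nx)\in N(U')^\circ\psi(x)$ is thus of positive measure. It is $U$-invariant, hence conull. By Lemma 3.1, it defines a measurable function with values in $N(U')^\circ/U'$. This function is also $U$-invariant, and therefore constant.

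Taking products, we obtain a measurable, hence continuous, homomorphism $\varphi$. The same construction for $\psi^{-1}$ gives its inverse. ∎

**Proposition 6.2.** *Let $n\in N(U)^\circ$ and $n'\in\varphi(nU)$. Define $\omega:X\to U'$ by $\psi(nx)=n'\omega(x)\psi(x)$. Suppose that $\nu_r(n^{\pm1})\le L$ and $N_r^*(n'^{\pm1})\le L$ for all $r$. There are an exponent $c>0$ and a large set $K$, both independent of $n$, such that*
$$m\{x\in K\cap n^{-1}K:|\omega(x)|>M\}\ll L^{O(1)}M^{-c}.$$

*Proof.* Choose $K$ so that Corollary 5.2 holds for $\psi$ on $K$ and for $\psi^{-1}$ on $\psi(K)$. Require also that Proposition 4.1 holds for $N_r^*$ on $\psi(K)$, and that $m\ll\psi^{-1}_*m'$ on $K$ with a bounded density.

Fix $\epsilon$ small compared with $\kappa$. For $w\in U'$, let $r(w)$ be the least dyadic $r$ with $N_r^*(w)\le r^\epsilon$. By Lemma 3.5, this exists and $|w|\ll r(w)^{O(1)}$. Moreover $N_r^*(w)\asymp r^\epsilon$ for $r=r(w)$. So it suffices to prove that
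$$A=\{x\in K\cap n^{-1}K:r(\omega(x))=r\}$$
has measure $\ll L^{O(1)}r^{-\epsilon/d}$. We may assume that $r$ exceeds a large constant times a large fixed power of $L$.

Among the $\xi$ with $\nu_r(\xi)\le\delta/4$, choose $\xi_1,\dots,\xi_d$ maximizing the determinant of the vectors $e^{\xi_i}\mathbf o$. By Lemma 3.5(1), $N_r^*(w)\ll\max_i\|we^{\xi_i}\mathbf o\|_r^*$. Splitting $A$ into $d$ parts, we may assume that a single $\xi=\xi_i$ satisfies
$$\|\omega(x)e^\xi\mathbf o\|_r^*\gg r^\epsilon\qquad(x\in A).\tag{6.2}$$

Fix $y\in X'$, and let $I=\{s\in[0,1]:e^{s\xi}y\in\psi(A)\}$. By Fubini's theorem it suffices to bound $|I|$. For $s\in I$ put $x_s=\psi^{-1}(e^{s\xi}y)$ and $w_s=\omega(x_s)$.

Fix $s_0\in I$. Corollary 5.2 for $\psi^{-1}$ gives $x_s=g_sx_{s_0}$ with $\nu_r(g_s^{\pm1})\ll1$. Cover this ball of $(\operatorname{End}V,\nu_r)$ by balls of radius a small multiple of $L^{-2}$. This divides $I$ into $\ll L^{O(1)}$ pieces, on each of which
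$$\nu_r(ng_sg_t^{-1}n^{-1}-1)\le\delta.$$

Let $s,t$ lie in one piece. Corollary 5.2 gives $\psi(nx_s)=\theta\psi(nx_t)$ with $N_r(\theta)\ll1$. Put $\tilde\theta=n'^{-1}\theta n'$, so that $N_r^*(\tilde\theta^{\pm1})\ll L^2$. The element
$$\gamma=w_s^{-1}\tilde\theta\,w_te^{(t-s)\xi}$$
fixes $\psi(x_s)$, and $N_r^*(\gamma)\ll L^2r^{O(\epsilon)}$. Hence $\gamma=e$. Since $w_s$ fixes $\mathbf o$, we get
$$\|w_te^{(t-s)\xi}\mathbf o\|_r^*=\|\tilde\theta^{-1}\mathbf o\|_r^*\ll L^2.\tag{6.3}$$

The function $s\mapsto w_te^{s\xi}\mathbf o$ is an exponential polynomial of order at most $d$, with bounded exponents. For such functions, $\sup_{[-1,1]}|f|\ll|J|^{-d}\sup_J|f|$ for every measurable $J\subset[-1,1]$ [Na]. Comparing (6.2) with (6.3), each piece has measure $\ll(L^2r^{-\epsilon})^{1/d}$. Summing over the pieces completes the proof. ∎

## 7. Renormalization

We prove Theorem 1.3. By Proposition 5.3, the results of §6 apply.

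Let $a=\exp\mathbf a$, choose $a'\in\varphi(aU)$, and let $\lambda>1$ be the least eigenvalue of $\operatorname{Ad}a$ on $\mathfrak u$. By the Mautner phenomenon, an eigenfunction of $a$ is $U$-invariant. So $a$ is weakly mixing. Put
$$\psi_n(x)=a'^{-n}\psi(a^nx)=\omega_n(x)\psi(x),\qquad\omega_n(x)\in U'.$$
On a conull set we have
$$\omega_{n+k}(x)=a'^{-n}\omega_k(a^nx)a'^n\,\omega_n(x),\tag{7.1}$$
$$a'^{-n}\tau(a^nua^{-n},a^nx)a'^n=\omega_n(ux)\tau(u,x)\omega_n(x)^{-1}.\tag{7.2}$$

### 7.1. Contraction

We claim that
$$\|\operatorname{Ad}(a'^{-n})|_{\mathfrak u'}\|\ll\lambda^{-n}.\tag{7.3}$$
Let $\psi$ be Lipschitz on $K$, with $m(K)>1/2$. Fix $n$, and let $F\subset K\cap a^{-n}K$ be a set of positive measure on which $\omega_n$ is bounded.

Let $\zeta\in\mathfrak u'$ be a unit vector. By Poincaré recurrence in $\psi(a^nF)$, there are arbitrarily large $s$ such that $e^{s\zeta}=\tau(a^nua^{-n},a^nx)$ with $x,ux\in F$. Then $|a^nua^{-n}|\ll s$, so $|u|\ll\lambda^{-n}s$. By (7.2),
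$$|a'^{-n}e^{s\zeta}a'^n|\le C\lambda^{-n}s+C_n,$$
with $C$ independent of $n$. Letting $s\to\infty$ proves (7.3) on $\mathfrak u'/[\mathfrak u',\mathfrak u']$. The spectral radius of $\operatorname{Ad}(a'^{-1})$ on $[\mathfrak u',\mathfrak u']$ is then at most $\lambda^{-2}$, and (7.3) follows. In particular $a'$ is ergodic.

### 7.2. Convergence

Proposition 6.2 applies to $a^k$ with $L=C^k$. Fix a small $\epsilon>0$ and a much smaller $\epsilon'>0$. By the Borel–Cantelli lemma, for a.e. $x$ and all large $n$,
$$|\omega_k(a^nx)|\le e^{\epsilon n}\qquad\text{whenever }k\le\epsilon'n\text{ and }a^nx,\ a^{n+k}x\in K.$$
By the ergodic theorem, consecutive visits $n<n+k$ of $x$ to $K$ satisfy $k=o(n)$. So (7.1) and (7.3) show that $\omega_n(x)$ converges along these visits.

Two sets $K$ of measure greater than $1/2$ have infinitely many visits in common. Hence the limit $\omega(x)$ does not depend on $K$, and $\omega_n\to\omega$ in measure. Put $\psi_\infty=\omega\psi$. Then $\psi_\infty(ax)=a'\psi_\infty(x)$.

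The Cesàro averages of $(\psi_n)_*m=a'^{-n}_*\psi_*m$ converge to $m'$. Therefore $(\psi_\infty)_*m=m'$.

### 7.3. An equivariant direction

Let $u_s=e^{s\zeta}$ be ergodic, where $\operatorname{Ad}(a)\zeta=\lambda\zeta$. The cocycle of $\psi_\infty$ is $\tau_\infty(u,x)=\omega(ux)\tau(u,x)\omega(x)^{-1}$.

If $x$ and $u_sx$ lie in a suitable conull set, they have infinitely many simultaneous visits to $K$. At such a visit $n$, the left side of (7.2) for $u=u_s$ has length $\ll\lambda^{-n}(\lambda^n|s|+1)$. In the limit,
$$|\tau_\infty(u_s,x)|\ll|s|.$$

So for a.e. $x$, the curve $s\mapsto\tau_\infty(u_s,x)$ agrees a.e. with a Lipschitz curve. Its logarithmic derivative is $f(u_sx)$ for a bounded measurable $f:X\to\mathfrak u'$. Equivariance gives $f(ax)=\lambda^{-1}\operatorname{Ad}(a')f(x)$. By weak mixing, $f$ is a constant $\zeta'$. Hence
$$\psi_\infty(u_sx)=e^{s\zeta'}\psi_\infty(x).$$

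### 7.4. Proof of Theorem 1.3

The graph of $\psi_\infty$ carries an ergodic invariant probability measure for the unipotent flow $(u_s,e^{s\zeta'})$. By Ratner's theorem [R4], this is the invariant measure on a closed orbit of a connected group $L<G\times G'$.

Both marginals are Haar measures, so $L$ projects onto $G$ and onto $G'$. An element $(e,g')\in L$ preserves the graph. So $g'$ acts trivially on $X'$, and $g'=e$. Thus $L$ is the graph of a surjective homomorphism $\Phi$, and $\psi_\infty(g\Gamma)=\Phi(g)g_0\Gamma'$ a.e.

For $g\in G$ and a.e. $x$, we have $gx\in Ux$ if and only if $\Phi(g)\psi_\infty(x)\in U'\psi_\infty(x)$. By Lemma 3.1, $\Phi^{-1}(U')=U$. The kernel of $\Phi$ is then normal and unipotent, hence trivial.

Finally, two typical points with the same image under $\psi_\infty$ lie on one $U$-orbit. They coincide because $U'$ acts essentially freely. So $\Phi(\Gamma)=g_0\Gamma'g_0^{-1}$. ∎

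## 8. Enlarging the acting group

In this section both lattices are irreducible.

**Proposition 8.1.** *Suppose that neither $U$ nor $U'$ is horospherical or renormalizable. Then there are connected unipotent groups $W\supsetneq U$ and $W'\supsetneq U'$, neither of them horospherical, such that $\psi$ is a Lipschitz orbit equivalence between $(X,W)$ and $(X',W')$.*

### 8.1. The asymptotic cocycle

The arguments of this subsection follow Pansu [Pa]. Compare [Au, Ca] for integrable cocycles of discrete nilpotent groups.

**Lemma 8.2.** *Fix windows on both sides. Suppose that the rescaled cocycle $\tau(u,\cdot)$ is bounded in probability, uniformly in $r$ and $u\in\mathcal B_r$. Consider a collection of families $u_r$ whose rescaled limits $u_\infty$ generate $\operatorname{gr}U$. If for each family the rescaled $\tau(u_r,\cdot)$ converges in probability to a constant $\Xi(u_\infty)$, then $\Xi$ extends to a continuous homomorphism $\operatorname{gr}U\to\operatorname{gr}U'$.*

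*Proof.* By the cocycle identity and the invariance of $m$, the convergence extends to words in the families. If a word has its limit near $e$, it lies in $\mathcal B_{tr}$ with $t$ small. Its image then lies in $\mathcal B'_{Ctr}$ with probability at least $1/2$. So $\Xi$ is well defined and continuous. ∎

**Lemma 8.3.** *There is a linear isomorphism $J:\mathfrak u/[\mathfrak u,\mathfrak u]\to\mathfrak u'/[\mathfrak u',\mathfrak u']$ such that, if $\zeta'$ represents $J\zeta$,*
$$|\tau(e^{r\zeta},\cdot)e^{-r\zeta'}|=o(r)\qquad\text{in probability}.$$
*Moreover, the derivative of $\varphi$ takes nilpotent elements to cosets of nilpotent elements.*

*Proof.* For $\zeta\ne0$, the map $e^\zeta$ is ergodic. Induce it on a set $K$ on which $\psi$ is Lipschitz. By Kac's lemma, the induced cocycle with values in $\mathfrak u'/[\mathfrak u',\mathfrak u']$ is integrable. So along returns to $K$, the abelianized $\tau(e^{t\zeta},x)/t$ tends to a constant $J\zeta$.

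The gaps between returns up to time $r$ are $o(r)$. Hence every limit of the rescaled curves $t\mapsto\tau(e^{tr\zeta},x)$ is a Lipschitz curve in the Carnot group $\operatorname{gr}U'$. Such a curve is determined by its abelianization, which here is a line. This proves the displayed estimate.

By Lemma 8.2, $J$ is the degree one part of a graded homomorphism. This homomorphism is injective by the lower Lipschitz bound. By symmetry the dimensions agree, so it is an isomorphism.

Let $\xi\in\operatorname{Lie}N(U)$ be nilpotent, and let $\xi'$ represent its image. The cocycle identity gives $J\operatorname{Ad}(n)=\operatorname{Ad}(n')J$ for $n'\in\varphi(nU)$. So $\operatorname{ad}\xi'$ is nilpotent on $\mathfrak u'/[\mathfrak u',\mathfrak u']$, and hence on $\mathfrak u'$.

Put $\mathfrak n_0=\mathfrak u'$ and $\mathfrak n_{j+1}=\{\eta:[\mathfrak u',\eta]\subset\mathfrak n_j\}$. These spaces exhaust $\mathfrak g'$. Since $\varphi$ is an isomorphism, $\operatorname{ad}\xi'$ is nilpotent on $\mathfrak n_1/\mathfrak n_0$. The space $\mathfrak n_{j+1}/\mathfrak n_j$ embeds equivariantly in $\operatorname{Hom}(\mathfrak u',\mathfrak n_j/\mathfrak n_{j-1})$. By induction, $\operatorname{ad}\xi'$ is nilpotent on $\mathfrak g'$. ∎

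### 8.2. The choice of $W$

Consider unipotent subalgebras $\mathfrak w$ with $\mathfrak u\subsetneq\mathfrak w\subset\operatorname{Lie}N(U)$. Call $\mathfrak w$ **movable** if
$$\mathfrak w=\sum_{k\ge0}(\operatorname{ad}\mathbf v)^k\mathfrak u\qquad\text{for some }\mathbf v\in\mathfrak g.$$
Suppose $\mathbf v$ normalizes a unipotent subalgebra $\mathfrak w_0$ between $\mathfrak u$ and $\operatorname{Lie}N(U)$, but does not normalize $\mathfrak u$. Then this sum is spanned by the ideals $\operatorname{Ad}(e^{t\mathbf v})\mathfrak u$ of $\mathfrak w_0$. So it is a movable subalgebra of $\mathfrak w_0$.

Movable subalgebras exist. Indeed, let $\mathfrak w_0\supset\mathfrak u$ be maximal unipotent in $\operatorname{Lie}N(U)$. If its normalizer normalized $\mathfrak u$, then $\mathfrak w_0$ would be maximal unipotent in $\mathfrak g$. Its grading element would then make $U$ renormalizable.

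Among the movable subalgebras for $U$ and for $U'$, choose one over which $\mathfrak u$ or $\mathfrak u'$ has least codimension. By symmetry we may assume that it is $\mathfrak w\supset\mathfrak u$. Put $W=\exp\mathfrak w$ and $v_t=e^{t\mathbf v}$. Define $W'$ by $W'/U'=\varphi(W/U)$. It is unipotent by Lemma 8.3.

Neither $W$ nor $W'$ is horospherical. Suppose, for instance, that $W'$ were. Its grading element acts as a scalar on $\mathfrak w'/[\mathfrak w',\mathfrak w']$. It therefore normalizes a hyperplane of $\mathfrak w'$ containing $\mathfrak u'+[\mathfrak w',\mathfrak w']$. By minimality it normalizes $\mathfrak u'$, so $U'$ would be renormalizable.

By Proposition 6.1 and Fubini's theorem, $\psi$ is an orbit equivalence between $(X,W)$ and $(X',W')$, after a null set is removed. We still write $\tau$ for its cocycle. It satisfies
$$\tau(w,x)U'=\varphi(wU).\tag{8.1}$$
From now on, $V$, $\mathbf o$, $\pi$ and $N_r$ refer to $W'$.

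### 8.3. A family of windows

Fix a small $\kappa_0>0$, to be chosen below. For $0<\sigma\le1$, let $\mathcal B^\sigma$ be the windows on $W$ for the filtration generated by:

- $\mathfrak w$ in degree $\kappa_0$;
- the spaces $\mathfrak w_k=\sum_{j\le k}(\operatorname{ad}\mathbf v)^j\mathfrak u$ in degree $1-k\sigma$, whenever this is positive.

Define $\mathcal B'^\sigma$ on $W'$ in the same way, replacing $\mathfrak w_k$ by the preimage of $\varphi(\mathfrak w_k/\mathfrak u)$. Then $\varphi$ identifies the two quotient filtrations.

The derivation $\operatorname{ad}\mathbf v$ lowers degrees by at most $\sigma$. So conjugation by $v_t$ maps $\mathcal B_r^\sigma$ into $\mathcal B^\sigma_{Cr}$ when $|t|\ll r^{-\sigma}$.

Consider a statement involving $x$, $r$ and some random variables. We say that it holds **almost always** if, for each $\eta>0$, it has probability greater than $1-\eta$ for all $x$ in a large set and all large $r$. Its constants may depend on $\eta$.

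A **step** multiplies a point by a uniformly distributed element of a window, or of an interval containing $e$ in a one-parameter subgroup. By the maximal inequality, after boundedly many steps a point almost always lies in any prescribed large set.

**Lemma 8.4.** *Fix windows on $W$. Let $g_r(p)$ be analytic maps from a cube to $W$ which, after rescaling, converge in $C^1$ to a polynomial map. Suppose that the image of the limit contains $e$ and generates $\operatorname{gr}W$. Then there is $c_0>0$ such that the law of a suitable word, in independent copies of $g_r(p)$ and their inverses, dominates $c_0$ times the uniform measure on $\mathcal B_{c_0r}$ for all large $r$.*

*Proof.* A long enough word in the limit map is a submersion at some interior point. Multiplying it by the inverse of an independent copy gives a submersion at a point mapped to $e$. This persists for large $r$. ∎

Together with (3.4), the lemma gives a criterion.

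**(L)** Suppose the filtration of $\mathfrak w$ is generated by vectors $\xi_i$ in degrees $\alpha_i$. Suppose that for each $i$, almost always, $\tau(e^{t\xi_i},x)\in\mathcal B'_{Cr}$ for a uniformly distributed $t$ with $|t|\le r^{\alpha_i}$. Then $\psi$ is Lipschitz for these windows.

**Lemma 8.5.** *If $\kappa_0$ is small, the windows $\mathcal A=\mathcal B^1$ and $\mathcal A'=\mathcal B'^1$ are admissible.*

*Proof.* The filtration is generated by $\mathfrak u$ in degree 1 and $\mathfrak w$ in degree $\kappa_0$. The hypothesis of (L) is clear for vectors in $\mathfrak u$.

Let $\xi\in\mathfrak w$, let $\xi'$ represent its image under $\varphi$, and let $|t|\le r^{\kappa_0}$. By (6.1), (3.2) and Lemma 3.5, Proposition 6.2 applies to $e^{t\xi}$ and $e^{t\xi'}$ with $L\ll r^{O(\kappa_0)}$. Take $M=r^{1/2}$. For small $\kappa_0$, the resulting bound is a negative power of $r$. The Borel–Cantelli lemma over dyadic $r$ shows that, almost always,
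$$\tau(e^{t\xi},x)\in e^{t\xi'}U'_{C\sqrt r}.\tag{8.2}$$
So (L) applies to $\psi$, and by symmetry to $\psi^{-1}$. ∎

### 8.4. Improving the windows

**Proposition 8.6.** *There is $c>0$, independent of $\sigma$, such that if $\mathcal B^\sigma,\mathcal B'^\sigma$ are admissible, then so are $\mathcal B^{(1-c)\sigma},\mathcal B'^{(1-c)\sigma}$.*

*Proof.* Write $\mathcal B$ for the old windows and $\mathcal B^+$ for the new ones. Put $\sigma^+=(1-c)\sigma$ and $I_r=[-r^{-\sigma^+},r^{-\sigma^+}]$. Degrees increase by $O(c)$, so $\mathcal B_r^+\subset\mathcal B_{Cr^{1+O(c)}}$. Throughout, $r$ is large and $K$ is a suitable large set.

*Step 1: commutation.* Let $t\in2I_r$ and $w\in\mathcal B^+_{Cr}$, and suppose $z,wz,v_tz,v_twz\in K$. Put
$$\theta=\theta(v_tz,z),\quad\theta'=\theta(v_twz,wz),\quad P=\tau(v_twv_{-t},v_tz),\quad Q=\tau(w,z).$$
We claim that
$$P\theta=\theta'Q.\tag{8.3}$$
The automorphism $h(u)=v_{-t}uv_t$ maps $\mathcal B_s$ into $\mathcal B_{C_0s}$ for all $s\le r^{1-c}$. So Lemma 5.1 applies at scale $r^{1-c}$ with $\epsilon=0$, its first condition being supplied by the maximal inequality. It gives $N_r(\theta),N_r(\theta')\ll r^{O(c)}$.

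The same bound holds for $P$ and $Q$, by admissibility and (3.5). The element $Q^{-1}\theta'^{-1}P\theta$ fixes $\psi(z)$. For small $c$, it is trivial by Proposition 4.1. This proves (8.3).

Note that $\theta,\theta'\to e$ as $r\to\infty$. By (8.1), $QU'$ lies in the image of $\mathcal B'^+_{Cr}$.

*Step 2: bounding $Q$.* Let $\mathcal D$ be either $\mathcal A'$ or $\mathcal B'^+$, with boxes $\mathfrak d_r$. Fix $z$ and $t$. Suppose that (8.3) holds for a set of $P\in\mathcal D_{Cr}$ whose unit neighbourhood has volume $\gg\operatorname{vol}\mathcal D_r$. We claim that
$$H(P)=\pi(P\theta)$$
is defined on any fixed dilate $\mathcal D_{C'r}$, and has its values in $\mathcal B'^+_{O(r)}$.

On the given neighbourhood, $\|P\theta\mathbf o-\mathbf o\|=o(1)$. By (3.3), this holds on all of $\mathcal D_{C'r}$. So $H$ is defined there. Its coordinates are quotients of polynomials of bounded degree, with denominators $1+o(1)$.

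The rescaled coordinates of $H(P)U'$ are bounded on the given neighbourhood. By (3.3) and Markov's inequality for polynomials, they are bounded on $\mathcal D_{C'r}$, together with their derivatives along vectors of $\mathfrak d_r$.

Now let $\zeta\in\mathfrak d_r$ with $\|\zeta\|\le r$, and let $\dot H$ be the logarithmic derivative of $H$ along $\zeta$. By (3.1), $\dot H=\zeta+o(r)$. We have just seen that $\dot H\in C\mathfrak b'^+_r+\mathfrak u'$. Since $\mathfrak u'$ has degree at least 1, these two facts give
$$\dot H=\zeta+o(r),\qquad\dot H\in C\mathfrak b_r'^+.\tag{8.4}$$

The filtration of $\mathcal D$ is generated in degrees at most 1. So every element of $\mathcal D_{C'r}$ is a product of boundedly many such $e^\zeta$. Integrating (8.4) proves the claim.

In particular, whenever (8.3) holds with $P\in\mathcal D_{C'r}$, the element $QH(P)^{-1}$ is close to $e$, and $Q\in\mathcal B'^+_{O(r)}$.

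*Step 3: a random nearby orbit.* Choose $t_0,\dots,t_k\in I_r$ and $u_1,\dots,u_k\in\mathcal A_r$, uniformly and independently. Put
$$w_i=v_{-t_i}u_iv_{t_i},\qquad z_i=w_i\cdots w_1x,\qquad z_0=x.$$
The points $v_{t_1}z_0,\ v_{t_1}z_1,\ v_{t_2}z_1,\ v_{t_2}z_2,\dots$ are obtained from $x$ by successive steps. Each $v_{t_0}z_i$ is obtained by one more step. So almost always all of them lie in $K$.

By Markov's inequality, almost always the same is true of $v_{t_i}z_i$ and $v_{t_0}z_i$ for at least half of the values of $u_i$, the earlier variables and $t_0,t_i$ being fixed. Apply Steps 1 and 2 with $z=v_{t_0}z_{i-1}$, $t=t_i-t_0$ and $\mathcal D=\mathcal A'$. The volume hypothesis holds by Lemmas 8.5 and 3.3. We find that the cocycle from $v_{t_0}z_{i-1}$ to $v_{t_0}z_i$ lies in $\mathcal B'^+_{O(r)}$.

The rescaled limits of the $w_i$ generate $\operatorname{gr}W$ for the new filtration. So Lemma 8.4 gives the following. Almost always, for uniformly distributed $t\in I_r$ and $w\in\mathcal B^+_{c_0r}$,
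$$v_tx,\ v_twx\in K,\qquad\tau(v_twv_{-t},v_tx)\in\mathcal B'^+_{O(r)}.\tag{8.5}$$
By the invariance of $m$ and (3.4), the boundedness hypothesis of Lemma 8.2 holds for the new windows.

*Step 4: the volumes agree.* We apply Lemma 8.2 to the new windows and the families
$$e^{r^{\kappa_0}\xi}\quad(\xi\in\mathfrak w),\qquad v_{-t}e^{r\zeta}v_t\quad(\zeta\in\mathfrak u,\ t=sr^{-\sigma^+},\ |s|\le1).$$
By Proposition 6.2, as in (8.2), the rescaled images of the first family converge. The limit is the exponential of the class of $\xi'$ in degree $\kappa_0$.

For the second family, let $\zeta'$ represent $J\zeta$, and let $0\le\mu\le1$. For random $x$, Steps 1 and 2 apply with $\mathcal D=\mathcal A'$ with high probability. By Lemma 8.3 and (8.4), the element $\tau(v_{-t}e^{\mu r\zeta}v_t,x)$ then differs from $H(e^{\mu r\zeta'})$ by $o(1)$ in rescaled coordinates.

Consider any limit of the rescaled curves $\mu\mapsto H(e^{\mu r\zeta'})$. By (8.4), its logarithmic derivative has no components of degree greater than 1. Its component of degree 1 is the class of $\zeta'$. The components of degree less than 1 are determined by the projection to $W'/U'$, since $\mathfrak u'$ has degree at least 1. By (8.1), they are the images under $\varphi$ of the classes of
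$$\frac{(-s)^j}{j!}(\operatorname{ad}\mathbf v)^j\zeta\qquad\text{in degree }1-j\sigma^+,\quad j\ge1.$$
So the limit is a one-parameter subgroup that does not depend on $x$.

Lemma 8.2 now gives a homomorphism $\Xi:\operatorname{gr}W\to\operatorname{gr}W'$. Comparing coefficients of powers of $s$, we see that $\Xi$ takes the homogeneous generators of $\operatorname{gr}\mathfrak w$ onto those of $\operatorname{gr}\mathfrak w'$, preserving degrees. So $\Xi$ is graded and onto.

Since $\dim W=\dim W'$, the map $\Xi$ is an isomorphism. The two filtrations therefore have the same degrees, and $\operatorname{vol}\mathcal B_r^+\asymp\operatorname{vol}\mathcal B_r'^+$.

*Step 5: the given orbit.* Let $u\in\mathcal B_r^+$, and let $x,ux$ lie in a large set. Put $R=Cr$ with $C$ large. By Step 3, we can fix $t\in I_R$ such that (8.5) holds at scale $R$, at both $x$ and $ux$, for most $w\in\mathcal B^+_{c_0R}$. By (3.4),
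$$\tau(v_tuv_{-t},v_tx)\in\mathcal B'^+_{O(r)}.$$
We also have $wx\in K$ for most $w$. By Step 4 and Lemma 3.3, the hypothesis of Step 2 holds with $z=x$ and $\mathcal D=\mathcal B'^+$. Applying (8.3) with $w=u$ gives $\tau(u,x)\in\mathcal B'^+_{O(r)}$.

So $\psi$ is Lipschitz for the new windows, and they are admissible. ∎

### 8.5. Proof of Proposition 8.1

By Lemma 8.5 and Proposition 8.6, the windows $\mathcal B^\sigma$ are admissible for arbitrarily small $\sigma$. Fix such a $\sigma$, take $K$ from Lemma 5.1, and let $g=v_t$ for a small fixed $t\neq0$.

The automorphism $h(u)=g^{-1}ug$ satisfies condition (3) of Lemma 5.1 with $\epsilon=O(\sigma)$. Take $x_1=gx$ and $E=\{u:ux_1\in K\cap gK\}$. By the maximal inequality, conditions (1) and (2) hold for all $r$, on a set of $x$ of positive measure.

So $\theta=\theta(gx,x)$ satisfies $N_r(\theta)\ll r^{O(\sigma)}$ for all $r$. For small $\sigma$ this is $o(r^{\kappa_0})$. The polynomial $w\mapsto w\theta\mathbf o$ on $W'$ is therefore constant, and $\theta\in N(W')$. As in Proposition 6.1, there is $g'\in N(W')$ with $\psi(gx)\in W'g'\psi(x)$ a.e.

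Put $U_j=g^jUg^{-j}$ and $U_j'=g'^jU'g'^{-j}$ for $j\ge0$. For each $j$ there is a measurable $\omega_j:X\to W'$ such that
$$\tau(g^jug^{-j},g^jx)=\omega_j(ux)\,g'^j\tau(u,x)g'^{-j}\,\omega_j(x)^{-1}\qquad(u\in U).\tag{8.6}$$
Since $t$ is small, $\operatorname{ad}\mathbf v$ is a polynomial in $\operatorname{Ad}g$. So finitely many $U_j$ generate $W$. By (8.6) and (L), $\psi$ is Lipschitz for the standard windows of $W$ and $W'$.

The same argument applies to $\psi^{-1}$, once we know that the $U_j'$ generate $W'$. They generate a normal subgroup $W''$ of $W'$. By (8.1) and (8.6), the homomorphism $U_j\to W'/W''$ induced by $\varphi$ has bounded image, so it is trivial. Hence $W''=W'$. ∎

## 9. Proof of Theorem 1.1

By Proposition 5.3, we may assume that neither $U$ nor $U'$ is horospherical. Apply Proposition 8.1 as many times as possible. We obtain unipotent groups $W\supset U$ and $W'\supset U'$ for which $\psi$ is a Lipschitz orbit equivalence. Neither is horospherical, and one of them is renormalizable.

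Apply Theorem 1.3 to $\psi$ or to $\psi^{-1}$. It gives an affine isomorphism $\psi_\infty$, with linear part $\Phi$ satisfying $\Phi(W)=W'$, and a measurable $\omega:X\to W'$ with $\psi=\omega\psi_\infty$. Since $W'$ acts essentially freely,
$$\tau(u,x)\omega(x)=\omega(ux)\Phi(u)\qquad(u\in U).$$

Let $\mathbf o$ be a vector whose stabilizer is $U'$, and put $F(x)=\omega(x)^{-1}\mathbf o$. Then $F(ux)=\Phi(u)F(x)$. Orbits of one-parameter unipotent groups in a vector space are polynomial curves. By Poincaré recurrence, $F$ is therefore $U$-invariant, and hence constant.

Thus $\omega(x)\in U'\omega_0$ a.e. for some $\omega_0\in W'$, and $\omega_0\Phi(U)\omega_0^{-1}\subset U'$. Equality holds because $\dim U=\dim U'$, by the proof of Lemma 8.3. So $\psi$ differs from the affine isomorphism $\omega_0\psi_\infty$ by a displacement in $U'$. ∎

## Appendix A. Integrable orbit equivalences are Lipschitz

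An orbit equivalence is **integrable** if $\sup_{|u|\le1}\int|\tau(u,x)|\,dm<\infty$, and the same holds for its inverse. We show that it is then Lipschitz, by the argument behind Hajłasz's pointwise inequality [Ha].

Let $f(x)=\int_{U_2}|\tau(u,x)|\,du$, which is integrable. Let $Mf$ be the sum of $f$ and its maximal function over the balls $U_r$, $r\ge1$. Averaging (3.4) over $p\in U_1$ gives
$$|\tau(u,z)|\ll f(z)+f(uz)\qquad\text{for }|u|\le1.$$
Each $u\in U_{3r}$ is a product of $O(r)$ elements of $U_1$. Hence the average of $|\tau(u,px)|$ over $p\in U_r$ is $\ll rMf(x)$.

Let $D(r,x)$ be the average of $|\tau(p,x)|$ over $p\in U_r$. The cocycle identity gives
$$D(2r,x)\le D(r,x)+CrMf(x),$$
so $D(r,x)\ll rMf(x)$. Averaging (3.4) once more, we obtain
$$|\tau(u,x)|\ll(1+|u|)\big(Mf(x)+Mf(ux)\big).$$
The function $Mf$ is bounded on a large set. The same argument for $\psi^{-1}$ gives the lower bound. ∎
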